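\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\vep}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gB}{\mathfrak B}
\newcommand{\dd}{\mathsf d}
\newcommand{\HS}{\mathrm{HS}}
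\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bal}{Bal}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Joint law of the eigenvalues of perturbed non-normal matrices]{The joint law of the eigenvalues of randomly perturbed non-normal matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_N$ be $N\times N$ matrices whose scalar shifts have few small singular values, for instance Toeplitz matrices with a finite symbol. We find, up to a factor $e^{o(N^2)}$, the joint density of the eigenvalues of a vanishing complex Gaussian perturbation of $A_N$. It is the squared Vandermonde determinant times a Gaussian weight in the distance from $A_N$ to the matrices with the given spectrum. This yields large deviations for the empirical spectral measure, with an explicit rate function for Toeplitz matrices whose symbol traces a smooth simple curve. We also prove that the empirical spectral measure concentrates at speed $N^2$ for a broad class of non-Gaussian noises, vanishing or not. This last result includes the circular law.
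\end{abstract}

\maketitle

\section{Introduction}

For an $N\times N$ matrix $M$, let $s_1(M)\ge\dots\ge s_N(M)$ be its singular values, $L^M$ the empirical measure of its eigenvalues, $\|M\|$ its operator norm, and $\|M\|_2:=N^{-1/2}\|M\|_{\HS}$. We study
\[
X_N:=A_N+\vep_NN^{-1/2}E_N,
\]
where $A_N$ is deterministic and $E_N$ has i.i.d.\ complex entries. When the entries are standard complex Gaussians we write $G_N$ for $E_N$.

The basic example is the Toeplitz matrix $T_N=(a_{j-i})_{i,j\le N}$ of a Laurent polynomial $a(\zeta)=\sum_ka_k\zeta^k$. Basak, Paquette and Zeitouni \cite{BPZ} proved that, for $\gamma>\frac12$, the empirical measure of $T_N+N^{-\gamma}E_N$ converges to the image $\mu_a$ of the uniform law on the unit circle $\Sone$ under $a$. This limit agrees with what the pseudospectrum suggests \cite{TE}. However, as they observe, the pseudospectrum describes the worst perturbation and is not designed to produce empirical measures.

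We show that the worst case and the random case are tied by a formula. It involves the following analogue of the pseudospectrum, in which all the eigenvalues are prescribed at once.

\begin{dfn}[Backward error]
For $\lambda\in\C^N$, set
\[
\gb_N(\lambda):=\min\{\|M-A_N\|_2:\ M\text{ has eigenvalues }\lambda_1,\dots,\lambda_N\}.
\]
\end{dfn}

We put $L^\lambda:=\frac1N\sum_i\delta_{\lambda_i}$ and $\Delta(\lambda):=\prod_{i<j}(\lambda_i-\lambda_j)$, and we let $\dd$ be the bounded Lipschitz distance between probability measures on $\C$.

\begin{dfn}[Log-potential and energy]
For a measure $\nu$ with finite second moment, set
\[
\LL_\nu(z):=\int\log|z-w|\,d\nu(w),\qquad \Sigma(\nu):=\int\LL_\nu\,d\nu .
\]
For compactly supported probability measures, $\nu\preceq\nu'$ means that $\LL_\nu\le\LL_{\nu'}$ on $\C$.
\end{dfn}

Finally, let $n^M(z,t):=\frac1N\#\{i:s_i(M-z)\le t\}$.

\begin{assumption}\label{ass}
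\leavevmode
\begin{enumerate}[(i)]
\item The norms $\|A_N\|$ are bounded, and $A_N$ converges in $*$-moments to an element $x$ of a tracial von Neumann algebra.
\item $\vep_N\to0$, and $n^{A_N}(z,t)\le C_0|\log t|^{-3}$ for all $z\in\C$ and $\vep_N\le t\le\frac12$.
\end{enumerate}
\end{assumption}

Let $\nu_z$ be the law of $|x-z|$, and let $\mu$ be the Brown measure of $x$, which is defined by $\LL_\mu(z)=\int\log t\,d\nu_z(t)$. Part (ii) is a variant of the hypothesis in \cite{VZ}. It holds, for example, when $\vep_N$ decays polynomially and $A_N$ differs by rank $N^{1-c}$ from a normal matrix with $O((t^c+N^{-c})N)$ eigenvalues in every disc of radius $t$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold and let $E_N=G_N$. The eigenvalues of $X_N$, listed in uniformly random order, have a continuous density $p_N$. For each fixed $L$,
\begin{equation}\label{eq:main}
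p_N(\lambda)=|\Delta(\lambda)|^2\exp\Big(-N^2\Big[\frac{\gb_N(\lambda)^2}{\vep_N^2}+\Sigma(\mu)+o(1)\Big]\Big),
\end{equation}
uniformly over all $\lambda$ with $\gb_N(\lambda)\le L\vep_N$.
\end{theorem}

The remaining $\lambda$ have probability at most
\begin{equation}\label{eq:tail}
\P(\|G_N\|_{\HS}>LN)\le2^{N^2}e^{-L^2N^2/2}.
\end{equation}
Since $\gb_N(\lambda)^2=\frac1N\sum_i|\lambda_i|^2$ when $A_N=0$, formula \eqref{eq:main} is a counterpart of Ginibre's formula \cite{Gin} for a non-normal background.

To pass to empirical measures, define
\[
\gB^-(\nu):=\sup_{\delta>0}\ \liminf_{N\to\infty}\ \inf\{\gb_N(\lambda)^2/\vep_N^2:\ \dd(L^\lambda,\nu)<\delta\},
\]
and define $\gB^+$ in the same way with $\limsup$. These quantities are deterministic. Set
\[
I^\pm(\nu):=\Sigma(\mu)-\Sigma(\nu)+\gB^\pm(\nu)\quad\text{if }\nu\preceq\mu,\qquad I^\pm(\nu):=+\infty\quad\text{otherwise}.
\]

\begin{theorem}[Large deviations]\label{thm:ldp}
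In the setting of Theorem \ref{thm:main}, every probability measure $\nu$ satisfies
\begin{align*}
\lim_{\delta\downarrow0}\limsup_{N\to\infty}N^{-2}\log\P(\dd(L^{X_N},\nu)<\delta)&\le-I^-(\nu),\\
\lim_{\delta\downarrow0}\liminf_{N\to\infty}N^{-2}\log\P(\dd(L^{X_N},\nu)<\delta)&\ge-I^+(\nu).
\end{align*}
If $I^-=I^+$, then $L^{X_N}$ satisfies the large deviation principle at speed $N^2$ with this good rate function. Every subsequence has a further subsequence along which $I^-=I^+$.
\end{theorem}

\begin{remark}
This explains why noise selects the Brown measure. Every limiting spectrum that a perturbation of size $O(\vep_N)$ can produce is $\preceq\mu$. The eigenvalues form a Coulomb gas confined to these spectra, and among them $\mu$ is the unique maximizer of $\Sigma$.
\end{remark}

For Toeplitz matrices the rate can be computed. Let $\mu_0$ be the limit of the unperturbed measures $L^{T_N}$, which exists by \cite{SS,Hir}.

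\begin{theorem}\label{thm:toep}
Let $a$ be a non-constant Laurent polynomial, let $\gamma>\frac12$, and let $X_N=T_N+N^{-\gamma}G_N$. Then Assumption \ref{ass} holds with $\mu=\mu_a$, and
\begin{equation}\label{eq:rate}
I^-(\nu)=I^+(\nu)=\Sigma(\mu_a)-\Sigma(\nu)
\end{equation}
in each of the following cases.
\begin{enumerate}[(a)]
\item $\mu_0\preceq\nu\preceq\mu_a$.
\item $\nu\preceq\mu_a$, the symbol $a$ is injective on $\Sone$, and $a'$ has no zero on $\Sone$.
\end{enumerate}
In particular, for the symbols in (b) the full large deviation principle holds, with a rate function that does not depend on $\gamma$.
\end{theorem}

Taking $\nu=\mu_0$ in (a) gives, for every finite symbol, the cost of the event that the noise leaves the limiting spectrum where it was. For $a(\zeta)=\zeta+\tau/\zeta$ with $0<\tau<1$, the measures $\mu_a$ and $\mu_0$ are the equilibrium measures of an ellipse of capacity $1$ and of a segment of capacity $\sqrt\tau$. The cost is then $\frac12\log(1/\tau)$.

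\begin{remark}
The terms $\gB^\pm$ cannot be dropped in general. Perturb the unitary cyclic shift $A_N$ by $N^{-\gamma}G_N$, and let $\nu\preceq\mu$ with $\nu\ne\mu$. Then $\LL_\nu(0)<0$. If $L^{M_N}\to\nu$ and $\|M_N\|_2$ is bounded, $\det M_N$ is therefore exponentially small, which forces $\|M_N-A_N\|_{\HS}\ge1-o(1)$. On the other hand, deleting one entry of $A_N$ gives the Jordan block, to which Theorem \ref{thm:toep}(b) applies. Hence $I^\pm(\nu)$ equals $-\Sigma(\nu)$, $1-\Sigma(\nu)$ or $+\infty$ according as $\gamma<1$, $\gamma=1$ or $\gamma>1$.
\end{remark}

Our upper bound on the density needs neither Gaussian nor vanishing noise. It gives a non-Hermitian version of the concentration of the spectral measure.

\begin{theorem}[Concentration]\label{thm:conc}
Let the entries of $E_N$ have mean zero, variance one, and a fixed, almost everywhere continuous density $g$ on $\C$ with $g(w)\le Ce^{-c|w|^2}$. Suppose that one of the following holds.
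\begin{enumerate}[(a)]
\item Assumption \ref{ass} holds.
\item Assumption \ref{ass}(i) holds and $\vep_N=\vep>0$ is fixed. In this case $\mu$ and $\nu_z$ refer to $x+\vep\mathbf c$, where $\mathbf c$ is a circular element free from $x$.
\end{enumerate}
Then for every $\delta>0$ there is $c_\delta>0$ such that, for all large $N$,
\[
\P(\dd(L^{X_N},\mu)\ge\delta)\le e^{-c_\delta N^2}.
\]
\end{theorem}

With $A_N=0$ in (b), the circular law holds for such entries outside an event of probability $e^{-c_\delta N^2}$.

The proofs rest on two non-asymptotic inequalities. Let $\chi(M)(z):=\det(z-M)$, and equip polynomials with Lebesgue measure on their coefficients. For $\lambda\in\C^N$ and a Borel function $f\ge0$ on matrices, define
\begin{equation}\label{eq:omega}
\omega_\lambda(f):=c_N\iint f\big(U(\diag\lambda+T)U^*\big)\,dT\,dU,\qquad c_N:=\frac{\pi^{N(N-1)/2}}{\prod_{j<N}j!}.
\end{equation}
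Here $dU$ is the Haar probability measure on the unitary group and $dT$ is Lebesgue measure on strictly upper triangular matrices. The Schur integration formula \cite[Section 6.3]{HKPV} states that, under $f(M)\,dM$, the randomly ordered eigenvalues have density $|\Delta(\lambda)|^2\omega_\lambda(f)/N!$. Equivalently, $\chi(M)$ has density $\omega_\lambda(f)$ at the polynomial with roots $\lambda$.

Put $D_r(M):=\prod_{i\le N-r}s_i(M)$ and $\ell(z):=\log(e+|z|)$. Given $\mu$, call $M$ \emph{$(r,\beta)$-regular} if, for all $z\in\C$,
\begin{equation}\label{eq:regular}
\tfrac1N\log D_r(M-z)\ge\LL_\mu(z)-\beta\ell(z)\qquad\text{and}\qquad\LL_{L^M}(z)\le\LL_\mu(z)+\beta .
\end{equation}
Let $B(M,\rho)$ be the open ball for $\|\cdot\|_2$, and let $f^\rho(M):=\sup_{B(M,\rho)}f$.

\begin{theorem}[Upper bound]\label{thm:up}
Let $\mu$ be a compactly supported probability measure with continuous potential, and let $R\ge1$. There is $C=C(\mu,R)$ with the following property. Let $\theta=r/N\in(0,\frac14]$, $\rho\in(0,1]$ and $\beta\ge0$. If $f\ge0$ vanishes outside the $(r,\beta)$-regular matrices with $\|M\|_2\le R$, then for every $\lambda\in\C^N$,
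\[
\omega_\lambda(f)\le\exp\Big(N^2\Big[-\Sigma(\mu)+C\beta+C\sqrt\theta\log\frac1{\rho\theta}\Big]\Big)\int f^\rho(M)\,dM .
\]
\end{theorem}

By an ellipsoid we mean the open unit ball of a Hermitian norm.

\begin{theorem}[Lower bound]\label{thm:low}
Let $B\subset\C^D$ be an open Euclidean ball and let $F:B\to\C^N$ be holomorphic. Suppose that $F$ vanishes at the center of $B$ and has surjective differential there. If $\cE'\subset\cE$ are ellipsoids and $F(B)\subset\cE$, then
\[
\frac{\vol F^{-1}(\cE')}{\vol B}\ge\frac{\vol\cE'}{\vol\cE}.
\]
\end{theorem}

\subsection{Related results and extensions}
\'Sniady \cite{Sn} showed that Gaussian noise vanishing slowly enough drives the spectrum to the Brown measure. Polynomially small noise was treated in \cite{DH,GWZ,BPZ0,BPZ,SV1,SV2,VZ}. Recent work covers continuous symbols and exponentially small noise \cite{Bas}, and twisted Toeplitz matrices with rough symbols \cite{Noe}. For noise of fixed size see \cite{TVK}. These works prove laws of large numbers, mostly by bounding $\det(X_N-z)$ from below one $z$ at a time. Such a bound cannot reach speed $N^2$, because the determinant at a single point can be exponentially too small with probability $e^{-O(N)}$. The removal of the smallest singular values in \eqref{eq:regular} is borrowed from \cite{BPZ0,VZ}.

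For Hermitian matrices, concentration at speed $N^2$ is due to Guionnet and Zeitouni \cite{GZ}. Their proof uses the Lipschitz dependence of the eigenvalues on the entries, which fails here. In the plane, large deviations and concentration at this speed are known for Ginibre matrices and Coulomb gases \cite{BAZ,PH,CHM} and for zeros of random polynomials \cite{ZZ,BZ}. In all of these the joint density is explicit. We know of no earlier result at speed $N^2$ for the empirical measure in the setting of Theorems \ref{thm:main} and \ref{thm:conc}.

Partial Schur decompositions, which we use for Theorem \ref{thm:up}, are a familiar tool for local statistics \cite{EKS,MO}. Theorem \ref{thm:low} is an application of the convexity argument of B\l ocki \cite{Blo} and of Berndtsson and Lempert \cite{BL}.

We do not treat real or discrete noise. For symbols outside case (b) of Theorem \ref{thm:toep}, we compute $\gB^\pm$ only on the measures in case (a).

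\subsection*{Outline of the rest of the paper}
Section \ref{sec:outline} explains the ideas. Section \ref{sec:main} deduces Theorems \ref{thm:main}, \ref{thm:ldp} and \ref{thm:conc} from Theorems \ref{thm:up} and \ref{thm:low}, and Section \ref{sec:toep} treats Toeplitz matrices. The two inequalities are proved in Sections \ref{sec:up} and \ref{sec:low}. Appendix \ref{sec:app} collects facts on determinants and potentials.

\section{Outlines of the proofs}\label{sec:outline}

The factor $|\Delta(\lambda)|^2$ is the Jacobian from roots to coefficients. Thus \eqref{eq:main} says that the density of $\chi(X_N)$ is essentially flat, of height $e^{-N^2\Sigma(\mu)}$, on the polynomials with backward error $o(\vep_N)$.

For the upper bound, we bring a matrix into block triangular form with $K$ diagonal blocks. In these coordinates Lebesgue measure carries a Jacobian, the product of the squared resultants of the blocks. The measure $\omega_\lambda$ carries none. The Jacobian may be tiny at a given matrix. Its average over small perturbations of the diagonal blocks is nevertheless at least about $e^{N^2\Sigma(\mu)}$, because such perturbations regularize each block. The diagonal blocks hold only $N^2/K$ entries, so crude estimates suffice for them.

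For the lower bound, all characteristic polynomials of matrices near $A_N$ lie, after a translation, in one ellipsoid of volume about $e^{N^2\Sigma(\mu)}$. Theorem \ref{thm:low} then bounds the density from below at every polynomial that is attained.

The Gaussian weight arises because the directions $[A_N,S]$, which to first order do not move the spectrum, fill almost all of matrix space. The noise can take its typical value in these directions, and it pays only for the displacement transverse to the isospectral set.

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:ldp} and \ref{thm:conc} using Theorems \ref{thm:up} and \ref{thm:low}}\label{sec:main}

Rescaling $A_N$ and $\vep_N$ by the same constant, we assume $\|A_N\|\le1$. We write $A$ and $\vep$ for $A_N$ and $\vep_N$, and we take $N$ large throughout. We often use the inequalities
\[
\tfrac1N\textstyle\sum_i|s_i(M)-s_i(M')|^2\le\|M-M'\|_2^2,\qquad\int|z|^2\,dL^M\le\|M\|_2^2 .
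\]

\subsection{Regular matrices}
For $\eta>0$ set
\[
\Phi^M_\eta(z):=\frac1{2N}\sum_i\log(s_i(M-z)^2+\eta^2),\qquad\Phi_\eta(z):=\frac12\int\log(t^2+\eta^2)\,d\nu_z(t).
\]

\begin{lemma}\label{lem:reg}
Suppose that $\nu_z([0,t])\le C_1|\log t|^{-3}$ for all $z$ and all $t\le\frac12$. Then $\LL_\mu$ is continuous. Given $\beta,R>0$, there are $\eta,\theta_0>0$ such that a matrix with $\|M\|_2\le R$ is $(r,\beta)$-regular whenever $\theta=r/N\le\theta_0$ and, for all $z$ and all $t\le\frac12$,
\begin{equation}\label{eq:crit}
|\Phi_\eta^M(z)-\Phi_\eta(z)|\le\beta/2,\qquad n^M(z,t)\le\theta+C_1|\log t|^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
Consider measures on $[0,\infty)$ of mass at most one whose distribution function is at most $C_1|\log t|^{-3}$ for $t\le\frac12$. Integration by parts shows that the integral of $\frac12\log(1+\eta^2/t^2)$ tends to $0$ with $\eta$, uniformly over such measures. Choose $\eta\le1$ so that it is at most $\beta/4$.

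Applied to $\nu_z$, this gives $0\le\Phi_\eta-\LL_\mu\le\beta/4$. The continuity of $\LL_\mu$ and the second inequality in \eqref{eq:regular} follow.

It also applies to $\frac1N\sum_{i\le N-r}\delta_{s_i(M-z)}$. If $r\le N/2$, the other $r$ singular values are at most $\sqrt2(R+|z|)$. Hence $\frac1N\log D_r(M-z)\ge\Phi^M_\eta(z)-\beta/4-C\theta\ell(z)$, which gives the first inequality in \eqref{eq:regular}.
\end{proof}

\begin{corollary}\label{cor:reg}
Under Assumption \ref{ass}, $\LL_\mu$ is continuous, and there are $r_N\ge1$ and $\beta_N\to0$ such that every matrix in $B(A,\sqrt\vep)$ is $(r_N,\beta_N)$-regular. Moreover, uniformly over $\lambda$, over $\vep^3\le\rho\le1$ and over $f\ge0$ vanishing outside this ball,
\begin{equation}\label{eq:flat}
\omega_\lambda(f)\le e^{-N^2(\Sigma(\mu)-o(1))}\int f^\rho .
\end{equation}
\end{corollary}

\begin{proof}
The bound in Assumption \ref{ass}(ii) passes to the limit $\nu_z$. Fix $\eta$. The functions $\Phi^A_\eta$ converge pointwise to $\Phi_\eta$, are uniformly Lipschitz, and equal $\log|z|+O(1/|z|)$ at infinity. So they converge uniformly.

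Let $M\in B(A,\sqrt\vep)$. Then $|\Phi^M_\eta-\Phi^A_\eta|\le\sqrt\vep/\eta$. For $\vep^{1/4}\le t\le\frac12$ we also have
\[
n^M(z,t)\le n^A(z,2t)+\vep/t^2\le C_1|\log t|^{-3}.
\]
For smaller $t$, monotonicity gives $n^M(z,t)\le64C_1|\log\vep|^{-3}$. Thus \eqref{eq:crit} holds for each fixed $\beta$, with $r_N:=\lceil64C_1N|\log\vep|^{-3}\rceil$. We may therefore let $\beta=\beta_N\to0$ slowly.

Assumption \ref{ass}(ii) at an eigenvalue of $A$ gives $1/N\le C_0|\log\vep|^{-3}$. So $r_N/N=O(|\log\vep|^{-3})$, and Theorem \ref{thm:up} gives \eqref{eq:flat}.
\end{proof}

\subsection{Concentration}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
By Cram\'er's theorem, $\|E_N\|_{\HS}\le2N$ outside an event of probability $e^{-cN^2}$. On the complement of that event, $\|X_N\|_2\le R$ for a constant $R$.

\emph{Step 1.} We claim that, for each $\beta>0$, the matrix $X_N$ is $(r,\beta)$-regular outside an event of probability $e^{-cN^2}$. In case (a) we take $r=r_N$ and use Corollary \ref{cor:reg}. In case (b) we take $r=\lceil\theta N\rceil$, for any sufficiently small fixed $\theta$, and check \eqref{eq:crit}.

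The symmetrization of $\nu_z$ is a free convolution with the semicircle law of variance $\vep^2$ \cite{HL}, so its density is at most $1/(\pi\vep)$ \cite{Bia}. For $|z|$ larger than a constant, \eqref{eq:crit} follows from $\|X_N\|_2\le R$. For the other $z$, recall that singular values are $1$-Lipschitz in $z$. So \eqref{eq:crit} follows from finitely many inequalities
\begin{equation}\label{eq:test}
\Big|\frac1N\sum_i\psi(s_i(X_N-z))-\int\psi\,d\nu_z\Big|\le\delta',
\end{equation}
in which $\psi$ is smooth and even and $\psi''$ is integrable.

The left side of \eqref{eq:test} tends to $0$ in probability \cite{DS}. We upgrade this as in \cite{GZ}. Truncating the entries of $E_N$ at a large constant changes $X_N$ by an arbitrarily small amount in $\|\cdot\|_2$, outside an event of probability $e^{-cN^2}$. The function $\psi$ is a difference of even convex Lipschitz functions. For each of those, the average in \eqref{eq:test} is a convex, $O(1/N)$-Lipschitz function of the truncated entries. Talagrand's convex concentration inequality now proves the claim.

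\emph{Step 2.} Let $g_\Lambda(w):=\sup_{w'}g(w')e^{-\Lambda|w-w'|^2}$. By dominated convergence, $\int g_\Lambda\to1$ as $\Lambda\to\infty$. If $\varphi$ is the density of $X_N$ and $\rho=\xi\vep$, then
\[
\int\varphi^\rho\le e^{\Lambda\xi^2N^2}\Big(\int g_\Lambda\Big)^{N^2}.
\]
Choose $\Lambda$, and then $\xi$, so that this is at most $e^{\beta N^2}$. In case (b), also choose $\theta$ so small that $\sqrt\theta\log(1/\rho\theta)<\beta$. In case (a) this inequality holds for large $N$ with $\theta=r_N/N$.

Apply Theorem \ref{thm:up} to the restriction of $\varphi$ to the regular matrices with $\|M\|_2\le R$. On this event, $\chi(X_N)$ has density at most $e^{N^2(C\beta-\Sigma(\mu))}$. By Lemma \ref{lem:pot}(iv), the probability of this event together with $\dd(L^{X_N},\mu)\ge\delta$ is at most $\exp(N^2[m_\beta-\Sigma(\mu)+C\beta+o(1)])$, where
\[
m_\beta:=\sup\Big\{\Sigma(\nu):\ \int|z|^2d\nu\le R^2,\ \LL_\nu\le\LL_\mu+\beta,\ \dd(\nu,\mu)\ge\delta\Big\}.
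\]
These sets are compact and $\Sigma$ is upper semicontinuous on them. So $m_\beta\downarrow m_0$ as $\beta\downarrow0$, and $m_0<\Sigma(\mu)$ by Lemma \ref{lem:pot}(iii). It remains to take $\beta$ small.
\end{proof}

\subsection{Directions that do not move the spectrum}
For the rest of this section Assumption \ref{ass} holds and $E_N=G_N$. Set $H_N:=N^{-1/2}G_N$ and
\[
\mathcal F(H):=\min\{\|H-[A,S]\|_2:\ \|S\|\le\vep^{-1/4}\}.
\]
If $\|S\|\le\vep^{-1/4}$ and $\|H\|_2\le|\log\vep|$, expanding the exponentials gives
\begin{equation}\label{eq:conj}
\big\|e^{-\vep S}(A+\vep H)e^{\vep S}-A-\vep(H+[A,S])\big\|_2\le C\vep^{3/2}.
\end{equation}

\begin{lemma}\label{lem:F}
$\mathcal F(H_N)\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\cA:=[A,\cdot\,]$, acting on the $N^2$-dimensional space of matrices. We first show that for each $\alpha\in(0,\frac14)$ there is $t>0$ such that at most $2\alpha N^2$ singular values of $\cA$ are below $t$.

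By Theorem \ref{thm:conc}, there are matrices $A'$ with $\|A'-A\|\le3\vep$ and $L^{A'}\to\mu$. The eigenvalues of $\cA':=[A',\cdot\,]$ are the differences of those of $A'$. Since $\LL_\mu$ is continuous, $\mu$ has no atoms. So for some $\tau>0$, at least $k=\lceil(1-\alpha)N^2\rceil$ of these differences have modulus at least $\tau$. Weyl's inequality gives $\prod_{i\le k}s_i(\cA')\ge\tau^k$. As $\|\cA'\|\le3$, the singular value of index $\lceil(1-2\alpha)N^2\rceil$ is bounded below. The same is true for $\cA$, because $\|\cA-\cA'\|\le6\vep$.

Now let $\Pi:=(1-\cA\cA^*/4)^m$. The quantity $\E\|\Pi H_N\|_2^2=N^{-2}\tr\Pi^2$ is then as small as we wish if $m$ is a large constant. Moreover $H_N-\Pi H_N=[A,S]$ with
\[
S=\tfrac14\cA^*\textstyle\sum_{j<m}(1-\cA\cA^*/4)^jH_N .
\]
Since $\cA^*=[A^*,\cdot\,]$, we have $\|S\|\le2^m\|H_N\|$, which is at most $\vep^{-1/4}$ with probability tending to one.
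\end{proof}

\begin{lemma}\label{lem:transfer}
Fix $L$. There are radii $\varrho=\varrho_N$, with $\vep^2\le\varrho=o(\vep)$, for which the following holds. Let $\|M_0-A\|_2\le L\vep$. Let $\cZ$ be a Borel set that fills at least a fraction $q$ of the volume of $B(M,\varrho)$, for every $M$ similar to $M_0$ with $\|M-A\|_2\le(L+3)\vep$. Then
\[
\P(X_N\in\cZ)\ge q\exp\big(-N^2[\|M_0-A\|_2^2/\vep^2+o(1)]\big),
\]
where the $o(1)$ does not depend on $M_0$, $\cZ$ or $q$.
\end{lemma}

\begin{proof}
Write $M_0=A+\vep H_0$. By Lemma \ref{lem:F} there is $\kappa=\kappa_N\to0$, with $\kappa\ge\vep^{1/4}$ and independent of $H_0$, such that the event
\[
\mathcal G:=\{\mathcal F(H_N)\le\kappa,\ \|H_N\|_2\le2,\ |\tfrac1N\tr H_0^*H_N|\le\kappa\}
\]
has probability at least $\frac12$. Put $\varrho:=\sqrt\kappa\,\vep$.

On $\mathcal G$, by \eqref{eq:conj}, the matrix $Y:=A+\vep(H_0+H_N)$ is within $2\kappa\vep$ of a matrix $M$ similar to $M_0$. Let $W$ be uniform on $B(0,\varrho+2\kappa\vep)$ and independent of $H_N$. Since $B(M,\varrho)\subset B(Y,\varrho+2\kappa\vep)$,
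\[
\P(\mathcal G,\ Y+W\in\cZ)\ge\tfrac12q(1+2\sqrt\kappa)^{-2N^2}.
\]
Fix a value of $W$ for which this inequality holds conditionally. The density of $X_N$ with respect to the law of $Y+W$ is
\[
\exp\big(-N^2[\|H_N+H_0+W/\vep\|_2^2-\|H_N\|_2^2]\big).
\]
On $\mathcal G$ this is at least $\exp(-N^2[\|H_0\|_2^2+o(1)])$.
\end{proof}

\subsection{The joint density}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The density of $X_N$ is
\[
\varphi(M)=(N/\pi\vep^2)^{N^2}e^{-N^2\|M-A\|_2^2/\vep^2},
\]
and $p_N(\lambda)=|\Delta(\lambda)|^2\omega_\lambda(\varphi)/N!$ is continuous by \eqref{eq:omega}. It suffices to estimate $\omega_\lambda(\varphi)$ when the $\lambda_i$ are distinct. Write $\gb=\gb_N(\lambda)\le L\vep$.

\emph{Upper bound.} Consider first the matrices with $\|M-A\|_2>\vep|\log\vep|$. There $\varphi\le2^{N^2}e^{-N^2(\log\vep)^2/2}\tilde\varphi$, where $\tilde\varphi$ is the Gaussian density with doubled variance. Integrating out $T$ in \eqref{eq:omega} gives
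\[
\omega_\lambda(\tilde\varphi)\le c_N(N/2\pi\vep^2)^{N(N+1)/2}\le(C/\vep)^{2N^2}.
\]
So these matrices contribute at most $e^{-N^2(\log\vep)^2/3}$, which is negligible.

Let $f$ be the restriction of $\varphi$ to the matrices $M=A+\vep H$ that have eigenvalues $\lambda$ and satisfy $\|H\|_2\le|\log\vep|$. For such $H$, \eqref{eq:conj} shows that $\gb\le\vep\mathcal F(H)+C\vep^{3/2}$. The function $\mathcal F$ is $1$-Lipschitz. Hence, with $\rho=\vep^3$,
\[
\int f^\rho\le e^{o(N^2)}\,\P\big(\mathcal F(H_N)\ge\gb/\vep-o(1)\big)\le e^{-N^2(\gb^2/\vep^2-o(1))}.
\]
The last step uses Lemma \ref{lem:F} and Gaussian concentration, by which $\mathcal F(H_N)$ exceeds its median by $t$ with probability at most $e^{-N^2t^2}$. Now \eqref{eq:flat} gives the upper bound.

\emph{Lower bound.} Under $\mu^{\otimes N}$, the mean of $2N\sum_k\LL_\mu(z_k)-\log|\Delta(z)|^2$ is $(N^2+N)\Sigma(\mu)$. Fix points $z_1,\dots,z_N$ in the support of $\mu$ at which this expression is at most its mean. In the space of polynomials of degree less than $N$, consider the ellipsoid
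\[
\cE:=\Big\{Q:\ \sum_k|Q(z_k)|^2e^{-2N\LL_\mu(z_k)}<5Ne^{2N\beta_N}\Big\}.
\]
The map $Q\mapsto(Q(z_k))_k$ has real Jacobian $|\Delta(z)|^2$, so $\vol\cE\le e^{N^2(\Sigma(\mu)+o(1))}$. By Corollary \ref{cor:reg}, $\chi(M')-\chi(M)\in\cE$ for all $M,M'\in B(A,\sqrt\vep)$.

The differential of $\chi$ is surjective at every matrix $M$ with simple spectrum. If also $\|M-A\|_2\le(L+3)\vep$, Theorem \ref{thm:low} gives, for every ellipsoid $\cE'\subset\cE$,
\begin{equation}\label{eq:small}
\frac{\vol\{M'\in B(M,\varrho):\chi(M')\in\chi(M)+\cE'\}}{\vol B(M,\varrho)}\ge\vol(\cE')\,e^{-N^2(\Sigma(\mu)+o(1))}.
\end{equation}
Let $M_0$ attain the minimum in the definition of $\gb$. By Lemma \ref{lem:transfer},
\[
\P(\chi(X_N)\in\chi(M_0)+\cE')\ge\vol(\cE')\,e^{-N^2(\Sigma(\mu)+\gb^2/\vep^2+o(1))}.
\]
For fixed $N$, take $\cE'=t\cE$ and let $t\downarrow0$. This gives the lower bound on $\omega_\lambda(\varphi)$.
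\end{proof}

\subsection{Large deviations}
The lower bound in Theorem \ref{thm:ldp} is not immediate from \eqref{eq:main}. An attainable spectrum close to $\nu$ may be clustered, and then its Vandermonde determinant is small. The next proposition shows that such a spectrum can be spread out at no cost.

\begin{proposition}\label{prop:raise}
Let $\nu\preceq\mu$ with $\Sigma(\nu)>-\infty$, and let $t<\infty$. Suppose that there are matrices $M_N$ with $\limsup\|M_N-A_N\|_2^2/\vep_N^2\le t$, such that every limit point of $L^{M_N}$ is $\preceq\nu$. Then $\gB^+(\nu)\le t$ and, for every $\delta>0$,
\[
\liminf_{N\to\infty}N^{-2}\log\P(\dd(L^{X_N},\nu)<\delta)\ge\Sigma(\nu)-\Sigma(\mu)-t .
\]
\end{proposition}

\begin{proof}
After an arbitrarily small change, $M_N$ has simple spectrum. Fix a typical i.i.d.\ sequence $w_1,w_2,\dots$ with law $\nu$, and let $w=(w_1,\dots,w_N)$. By the strong law for $U$-statistics, $L^w\to\nu$ and $N^{-2}\log|\Delta(w)|^2\to\Sigma(\nu)$.

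Let $W_i(z):=\prod_{j\le N,\,j\ne i}(z-w_j)$. For each $\eta>0$, locally uniformly in $z$,
\[
\max_i\tfrac1N\log|W_i(z)|\le\tfrac12\int\log(|z-y|^2+\eta^2)\,d\nu(y)+o(1).
\]
As $\eta\downarrow0$ the integral decreases to $\LL_\nu\le\LL_\mu$, and $\LL_\mu$ is continuous. By Dini's argument, $\max_i|W_i|\le e^{N(\LL_\mu+o(1))}$ uniformly on the support of $\mu$. Hence, for some $\sigma_N=e^{-o(N)}\le1$, the ellipsoid
\[
\cE':=\Big\{\sum_ic_iW_i:\ \sum_i|c_i|^2<\sigma_N^2\Big\}
\]
is contained in $\cE$. The coefficient matrix of $W_1,\dots,W_N$ has determinant $\pm\Delta(w)$, so $\vol\cE'=e^{N^2(\Sigma(\nu)+o(1))}$.

Let $\cW_N$ be the set of polynomials in $\chi(M_N)+\cE'$ whose roots $\lambda$ satisfy $\frac1N\sum|\lambda_i|^2\le4$ and $\dd(L^\lambda,\nu)\ge\delta$. Any sequence $P_N\in\cW_N$ has $\limsup\frac1N\log|P_N|\le\LL_\nu$ pointwise. By Lemma \ref{lem:pot}(i), every limit point $\nu'$ of the root distributions satisfies $\nu'\preceq\nu$ and $\dd(\nu',\nu)\ge\delta$. By compactness and Lemma \ref{lem:pot}(ii)--(iv), $\vol\cW_N\le e^{N^2(\Sigma(\nu)-c)}$ for some $c>0$.

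Put $L=\sqrt t+1$, and let $M$ be similar to $M_N$ with $\|M-A\|_2\le(L+3)\vep$. Apply \eqref{eq:flat} to the indicator of $B(M,\varrho)$, with $\rho=\vep^3$. It shows that the matrices with $\chi\in\cW_N$ fill at most a fraction $e^{N^2(\Sigma(\nu)-\Sigma(\mu)-c+o(1))}$ of this ball. Comparing with \eqref{eq:small}, the set $\cZ:=\{M':\dd(L^{M'},\nu)<\delta\}$ fills at least a fraction $e^{N^2(\Sigma(\nu)-\Sigma(\mu)-o(1))}$ of it.

Lemma \ref{lem:transfer} now gives the probability bound. Since $\cZ$ meets $B(M_N,\varrho)$ and $\varrho=o(\vep)$, we also obtain $\gB^+(\nu)\le t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
If $\gB^-(\nu)<\infty$, then $\nu\preceq\mu$ by Corollary \ref{cor:reg} and Lemma \ref{lem:pot}(i). For the upper bound, integrate \eqref{eq:main} over the $\lambda$ with $\dd(L^\lambda,\nu)<\delta$ and $\gb_N(\lambda)\le L\vep$, using Lemma \ref{lem:pot}(iv). Bound the other $\lambda$ by \eqref{eq:tail}. Then let $\delta\downarrow0$ and $L\to\infty$.

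For the lower bound we may assume $I^+(\nu)<\infty$. A diagonal argument gives matrices $M_N$ with $L^{M_N}\to\nu$ and $\limsup\|M_N-A_N\|_2^2/\vep_N^2\le\gB^+(\nu)$. Proposition \ref{prop:raise} applies to them.

By \eqref{eq:tail}, $N^{-2}\log\P(\|X_N\|_2>2)\to-\infty$, so $L^{X_N}$ is exponentially tight. When $I^-=I^+$, the two local bounds therefore imply the large deviation principle \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ}. Finally, fix a countable basis of the weak topology. Along a subsequence, the infimum of $\gb_N^2/\vep_N^2$ over each basic set converges in $[0,\infty]$, and then $\gB^-=\gB^+$.
\end{proof}

\section{Proof of Theorem \ref{thm:toep}}\label{sec:toep}

Here $\vep_N=N^{1/2-\gamma}$. Let $a(\zeta)=\sum_{k=-d_2}^{d_1}a_k\zeta^k$, with $d_1,d_2\ge0$ minimal, and let $d=d_1+d_2$. The matrix $T_N$ differs by rank at most $d$ from the circulant matrix with eigenvalues $a(e^{2\pi ij/N})$. This gives Assumption \ref{ass}(i), with $\mu=\mu_a$.

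Factoring $a-z$ shows that $\{\zeta\in\Sone:|a(\zeta)-z|\le t\}$ is covered by $d$ arcs of length $Ct^{1/d}$, uniformly in $z$. Hence $n^{T_N}(z,t)\le Ct^{1/d}+C/N$, which gives Assumption \ref{ass}(ii).

Both sides of \eqref{eq:rate} are infinite if $\Sigma(\nu)=-\infty$. So we assume $\Sigma(\nu)>-\infty$ and prove that $\gB^+(\nu)=0$. In case (a) this is Proposition \ref{prop:raise} with $M_N=T_N$. We turn to case (b).

\emph{Step 1: determinants.} Transposing if necessary, we assume that $\Gamma:=a(\Sone)$ is positively oriented. Let $\Omega$ be its interior. The symbol is univalent near $\Sone$, with inverse $\zeta(z)$. For $s$ near $1$, the curves $\Gamma_s:=a(s\Sone)$ are simple and nested. Put
\[
\chi_N:=\chi(T_N),\qquad q_N(z):=\chi_N(z)\,e_1^*(z-T_N)^{-1}e_N .
\]
Up to sign, $q_N(z)$ is the Toeplitz determinant of order $N-1$ with symbol $\zeta^{-1}(z-a(\zeta))$.

We use the theorems of Gohberg--Feldman and Szeg\H{o} \cite{BS}. If a Laurent polynomial $b$ has no zero on $\Sone$ and has winding number zero, then $\|T_N(b)^{-1}\|$ is bounded for large $N$, and $\frac1N\log|\det T_N(b)|$ converges to the mean of $\log|b|$ over $\Sone$. Both statements are locally uniform in $b$.

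Replacing $b(\zeta)$ by $b(s\zeta)$ does not change the determinant. Together with Jensen's formula, this gives the following facts for $s_0<1<s$ close to $1$.
\begin{enumerate}[(1)]
\item The spectrum of $T_N$ lies inside $\Gamma_s$, and $\|(z-T_N)^{-1}\|\le C_s$ on $\Gamma_s$.
\item The polynomial $q_N$ has no zero on or inside $\Gamma_s$, and $\frac1N\log|q_N|\to\LL_\mu-\log s$ uniformly on $\Gamma_s$.
\item Locally uniformly on and outside $\Gamma_{s_0}$, we have $\frac1N\log|\chi_N|\to\LL_\mu-u_0$. Here $u_0=\log(1/|\zeta(z)|)$ between $\Gamma_{s_0}$ and $\Gamma$, and $u_0=0$ outside $\Gamma$.
\end{enumerate}

\emph{Step 2: prescribing the characteristic polynomial.} Let $Q$ have degree less than $N$. Set $f:=Q/q_N$ and $M:=T_N+e_Ne_1^*f(T_N)$. For $z$ outside $\Gamma_s$,
\[
e_1^*f(T_N)(z-T_N)^{-1}e_N=\frac1{2\pi i}\oint_{\Gamma_s}\frac{Q(y)}{\chi_N(y)}\,\frac{dy}{z-y}=\frac{Q(z)}{\chi_N(z)}.
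\]
Consequently
\begin{equation}\label{eq:place}
\chi(M)=\chi_N-Q,\qquad\|M-T_N\|\le C_s'\sup_{\Gamma_s}|Q/q_N| .
\end{equation}

\emph{Step 3: approximating $\nu$.} Outside $\overline\Omega$, the function $\LL_\nu-\LL_\mu$ is subharmonic and non-positive, and it tends to $0$ at infinity. So it vanishes there. Thus $\nu$ is supported on $\overline\Omega$, and it integrates harmonic polynomials as $\mu$ does. These are dense in $C(\Gamma)$, so $\mu=\nu|_\Gamma+\Bal(\nu|_\Omega)$, where $\Bal$ denotes balayage onto $\Gamma$.

For $t\in(0,1)$ and a compact set $K\subset\Omega$, let
\[
\alpha:=(1-t)\nu|_K,\qquad\nu':=\alpha+\mu-\Bal(\alpha).
\]
Then $\nu'$ is a probability measure with $\Sigma(\nu')>-\infty$, and $\nu'\to\nu$ as $t\downarrow0$ and $K\uparrow\Omega$. Since $\gB^+$ is lower semicontinuous, it suffices to show that $\gB^+(\nu')=0$.

The function $u:=\LL_\mu-\LL_{\nu'}\ge0$ is the Green potential of $\alpha$ in $\Omega$, and it vanishes outside $\Omega$. It is smooth up to the analytic curve $\Gamma$. The inner normal derivatives of $u$ and $u_0$ on $\Gamma$ are $2\pi$ times the arclength densities of $\Bal(\alpha)$ and $\mu$. Since $\Bal(\alpha)\le(1-t)\mu$, we can choose $s_0<1$ so that $K$ lies inside $\Gamma_{s_0}$ and $u<u_0$ on $\{s_0\le|\zeta(z)|<1\}$.

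\emph{Step 4: interpolation.} Take monic polynomials $W_N$ of degree $N$, with roots in $K\cup\Gamma$ whose distribution tends to $\nu'$. Then $\frac1N\log|W_N|\to\LL_{\nu'}$ locally uniformly off $K\cup\Gamma$. By (3), there is $c>0$ with $|\chi_N/W_N|\le e^{-cN}$ on $\Gamma_{s_0}$. Define
\[
h(z):=\frac1{2\pi i}\oint_{\Gamma_{s_0}}\frac{\chi_N(y)}{W_N(y)}\,\frac{dy}{z-y},
\]
so that $h=O(e^{-cN})$ locally uniformly off $\Gamma_{s_0}$.

Outside $\Gamma_{s_0}$, the function $h$ is the sum of the principal parts of $\chi_N/W_N$ at the poles inside $\Gamma_{s_0}$. So $W_Nh$ agrees there with a polynomial $Q$ of degree less than $N$. Inside $\Gamma_{s_0}$, the residue theorem gives $\chi_N-Q=-W_Nh$. Using (3) and $u\le u_0$ in the outer region, we conclude that
\[
\limsup\tfrac1N\log|\chi_N-Q|\le\LL_{\nu'}\qquad\text{off }\Gamma_{s_0}.
\]

Finally, choose $s>1$ with $\log s<c$. On $\Gamma_s$ we have $\LL_{\nu'}=\LL_\mu$, so by (2) the ratio $Q/q_N$ is exponentially small there. Thus \eqref{eq:place} produces matrices $M_N$ exponentially close to $T_N$. By Lemma \ref{lem:pot}(i), all limit points of $L^{M_N}$ are $\preceq\nu'$. Proposition \ref{prop:raise} gives $\gB^+(\nu')=0$. \qed

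\section{Proof of Theorem \ref{thm:up}}\label{sec:up}

We may assume that $f$ is bounded. Put
\[
K:=\lfloor\theta^{-1/2}\rfloor,\qquad\xi:=\sqrt\theta\log(1/\rho\theta).
\]
Write $N=n_1+\dots+n_K$, with the $n_i$ as equal as possible. Then $n_i\ge r$ and $N/2K\le n_i\le2N/K$. Split $\lambda$ accordingly into $\lambda^1,\dots,\lambda^K$. Constants may depend on $\mu$ and $R$.

\emph{Step 1: block coordinates.} Let $T'$ be strictly block upper triangular, and let $Y=(Y_1,\dots,Y_K)$ with $Y_i$ of size $n_i$. Write
\[
M(Y):=U(\oplus_iY_i+T')U^*,\qquad\mathcal R(Y):=\prod_{i<j}|\Res(\chi(Y_i),\chi(Y_j))|^2 .
\]
In \eqref{eq:omega} and in the Schur integration formula, replace $U$ by $U(\oplus_iU_i)$, with independent Haar matrices $U_i$. Then use the same two formulas in each block. With $c':=c_N/\prod_ic_{n_i}$, this gives
\begin{align*}
\omega_\lambda(f)&=c'\iint\Big[\int f(M(Y))\prod_i\omega_{\lambda^i}(dY_i)\Big]dT'\,dU,\\
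\int f^\rho&=c'\,\frac{\prod_in_i!}{N!}\iint\Big[\int f^\rho(M(Y))\,\mathcal R(Y)\,dY\Big]dT'\,dU .
\end{align*}
Since $N!/\prod n_i!\le K^N\le e^{C\xi N^2}$, it suffices to compare the two brackets for fixed $U$ and $T'$.

Let $m:=\sup_Yf(M(Y))$. We may assume $m>0$, and we fix $Y$ with $f(M(Y))\ge m/2$. Then $M:=M(Y)$ is $(r,\beta)$-regular and $\|M\|_2\le R$.

\emph{Step 2: volumes.} Let $Z_1,\dots,Z_K$ be independent, with $Z_i$ uniform on the ball $B_i$ of $n_i\times n_i$ matrices with $\|Z_i\|_{\HS}<\rho\sqrt{n_i}$. Then $\|M(Y+Z)-M\|_2<\rho$. So the two brackets are respectively at most and at least
\[
m\prod_i\omega_{\lambda^i}\big(\|\cdot\|_{\HS}\le R\sqrt N\big)\qquad\text{and}\qquad\frac m2\,\E\mathcal R(Y+Z)\prod_i\vol B_i .
\]
With $n=n_i$ and $q=n(n-1)/2$, Stirling's formula gives
\[
\omega_{\lambda^i}\big(\|\cdot\|_{\HS}\le R\sqrt N\big)\le c_n\frac{(\pi R^2N)^q}{q!}\le\Big(\frac{CN}{n^3}\Big)^q,\qquad\vol B_i=\frac{(\pi\rho^2n)^{n^2}}{(n^2)!}\ge\Big(\frac{\rho^2}n\Big)^{n^2}.
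\]
The ratio of these bounds is at most $(CK/\rho^2)^{n^2}$. Its product over $i$ is at most $e^{C\xi N^2}$. It remains to prove that
\begin{equation}\label{eq:res}
\E\mathcal R(Y+Z)\ge\exp\big(N^2[\Sigma(\mu)-C\beta-C\xi]\big).
\end{equation}

\emph{Step 3: regularizing the blocks.} Let $\mu_i$ be $1/N$ times the expected counting measure of the eigenvalues of $Y_i+Z_i$. Then $\bar\mu:=\sum_i\mu_i$ is a probability measure with second moment at most $(R+1)^2$. Lemmas \ref{lem:noise} and \ref{lem:block} give, for every $z$,
\begin{align*}
\LL_{\bar\mu}(z)&=\frac1N\sum_i\E\log|\det(Y_i-z+Z_i)|\\
&\ge\frac1N\sum_i\log D_r(Y_i-z)-C\xi\ \ge\ \frac1N\log D_r(M-z)-C\xi-\frac KN\log b^2,
\end{align*}
where $b:=\prod_{j\le r}\max(1,s_j(M-z))$. By the inequality of arithmetic and geometric means,
\[
b^2\le\big(1+(R+|z|)^2/\theta\big)^r .
\]
The regularity of $M$ therefore yields $\LL_{\bar\mu}\ge\LL_\mu-(\beta+C\xi)\ell$ on $\C$. We use this inequality twice:
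\begin{align*}
\Sigma(\bar\mu)&\ge\int\LL_\mu\,d\bar\mu-C(\beta+\xi)\\
&=\int\LL_{\bar\mu}\,d\mu-C(\beta+\xi)\ \ge\ \Sigma(\mu)-C'(\beta+\xi).
\end{align*}

Since $\log|z-w|\le\ell(z)+\ell(w)$, we also have
\[
\sum_i\Sigma(\mu_i)\le2\max_i\mu_i(\C)\int\ell\,d\bar\mu\le C/K .
\]
Finally, by Jensen's inequality and the independence of the blocks,
\[
N^{-2}\log\E\mathcal R(Y+Z)\ge\sum_{i\ne j}\int\LL_{\mu_i}\,d\mu_j=\Sigma(\bar\mu)-\sum_i\Sigma(\mu_i).
\]
This proves \eqref{eq:res}. \qed

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

Let $0$ be the center of $B$. After a linear change of coordinates in $\C^N$, the ellipsoid $\cE$ is the unit ball and $\cE'=\{\sum_ie^{2\alpha_i}|w_i|^2<1\}$, with all $\alpha_i\ge0$. Put $\alpha=\sum_i\alpha_i$, so that $\vol\cE'/\vol\cE=e^{-2\alpha}$. For $s\in\R$ define
\begin{align*}
\Omega_s&:=\Big\{y\in B:\ \sum_ie^{2\alpha_is}|F_i(y)|^2<1\Big\},\\
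k(s)&:=\sup\big\{|h(0)|^2:\ h\text{ holomorphic on }\Omega_s,\ \|h\|_{L^2(\Omega_s)}\le1\big\}.
\end{align*}

The domain $\{(\tau,y):y\in\Omega_{\operatorname{Re}\tau}\}$ is a sublevel set of a plurisubharmonic function on $\C\times B$, so it is pseudoconvex. Berndtsson's theorem \cite[Theorem 1.1]{Ber} states that, for a pseudoconvex domain, the logarithm of the diagonal Bergman kernel of the slices is plurisubharmonic in the parameter and the point. Thus $\log k(\operatorname{Re}\tau)$ is subharmonic in $\tau$. That is, $\log k$ is convex.

Complete $F$ to a system of holomorphic coordinates near $0$. In these coordinates, for $s\ge0$, the set $\Omega_s$ contains a polydisc with radii $ce^{-\alpha_1s},\dots,ce^{-\alpha_Ns},c,\dots,c$. The mean value inequality gives $k(s)\le Ce^{2\alpha s}$, with $C$ independent of $s$.

So $\log k(s)-2\alpha s$ is convex and bounded above on $[0,\infty)$, and hence non-increasing. Since $\Omega_0=B$, we have $k(0)=1/\vol B$. A constant test function gives $k(1)\ge1/\vol\Omega_1$. Therefore $\vol\Omega_1\ge e^{-2\alpha}\vol B$, which is the claim. \qed

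\appendix
\section{Facts on determinants and potentials}\label{sec:app}

For a matrix of any size, $D_r$ denotes the product of all but its $r$ smallest singular values.

\begin{lemma}\label{lem:block}
Let $M$ be block upper triangular, with diagonal blocks $Y_1,\dots,Y_K$ of size at least $r$. Let $b=\prod_{j\le r}\max(1,s_j(M))$. Then $D_r(M)\le b^{2(K-1)}\prod_iD_r(Y_i)$.
\end{lemma}

\begin{proof}
The singular values of a submatrix are at most those of $M$. By induction it therefore suffices to treat $K=2$. Write $\C^N=V_1\oplus V_2$, with $MV_1\subset V_1$ and $\dim V_i=n_i$. We may assume $D_r(M)>0$.

Let $V$ be spanned by the first $N-r$ right singular vectors. Then $V':=V\cap V_1$ has dimension $n_1-j$ for some $0\le j\le r$, and $V'':=V\ominus V'$ has dimension $n_2-r+j$. Let $\Pi$ be the orthogonal projection onto $(MV')^\perp$. The number $D_r(M)$ is the product of all singular values of $M|_{V'}$ and of $\Pi M|_{V''}$.

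Those of $M|_{V'}$ have product at most $D_j(Y_1)\le bD_r(Y_1)$. Since $(MV')^\perp=(V_1\ominus MV')\oplus V_2$, the map $\Pi M$ differs from $0\oplus Y_2$ by rank at most $j$. So the first $j$ singular values of $\Pi M|_{V''}$ have product at most $b$, and the other $n_2-r$ have product at most $D_r(Y_2)$.
\end{proof}

\begin{lemma}\label{lem:noise}
Let $Y$ be $n\times n$, let $1\le r\le n$, and let $Z$ be uniform on $\{\|Z\|_{\HS}<\rho\sqrt n\}$. For an absolute constant $c>0$,
\[
\E\log|\det(Y+Z)|\ge\log D_r(Y)+r\log\big(c\rho\sqrt{r/n}\big).
\]
\end{lemma}

\begin{proof}
The law of $Z$ is invariant under left and right multiplication by unitary matrices. So we may take $Y=\diag(s_1,\dots,s_n)$. The law is also invariant under rotating the phase of any one entry, and $\log|\det|$ is subharmonic in each entry. Hence the expectation can only decrease if we set to zero all entries of $Z$ outside the last $r\times r$ block $Z'$.

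This leaves $\log D_r(Y)+\E\log|\det(Y'+Z')|$, where $Y'$ is the corresponding block of $Y$. The function $w\mapsto\log|\det(wY'+Z')|$ is subharmonic and the law of $Z'$ is rotation invariant. So the last expectation is at least $\E\log|\det Z'|$.

Finally, $Z/\|Z\|_{\HS}$ has the law of $G_n/\|G_n\|_{\HS}$. The claim follows from $\E\log\|Z\|_{\HS}\ge\log(\rho\sqrt n)-1$, from $\E\log\|G_n\|_{\HS}\le\log n$, and from $\E\log|\det G_r|\ge\frac r2\log(cr)$.
\end{proof}

\begin{lemma}\label{lem:pot}
Let $\mathcal P_R$ be the weakly compact set of probability measures with second moment at most $R^2$.
\begin{enumerate}[(i)]
\item If $\nu_N\to\nu$ in $\mathcal P_R$, then $\LL_{\nu_N}\to\LL_\nu$ in $L^1_{\rm loc}$, and $\limsup\LL_{\nu_N}\le\LL_\nu$ pointwise. If $\LL_\nu\le\LL_{\nu'}$ almost everywhere and $\nu'$ is a compactly supported probability measure, then $\nu\preceq\nu'$.
\item $\Sigma$ is upper semicontinuous on $\mathcal P_R$. If $\lambda\in\C^N$ and $L^\lambda\to\nu$ in $\mathcal P_R$, then $\limsup N^{-2}\log|\Delta(\lambda)|^2\le\Sigma(\nu)$.
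\item If $\nu'\preceq\nu$, $\nu'\ne\nu$ and $\Sigma(\nu)>-\infty$, then $\Sigma(\nu')<\Sigma(\nu)$.
\item Let $\cW_N$ be Borel sets of monic polynomials of degree $N$ whose root distributions lie in $\mathcal P_R$. Then $\limsup N^{-2}\log\vol\cW_N$ is at most the supremum of $\Sigma$ over the limit points of these distributions.
\end{enumerate}
\end{lemma}

\begin{proof}
The convergence statements in (i) and (ii) are standard, and follow by truncating the logarithm \cite{ST}. An inequality between potentials that holds almost everywhere holds everywhere, by subharmonicity. Averaging it over a large circle then shows that $\nu$ has no mass outside that circle.

For (iii), we may assume $\Sigma(\nu')>-\infty$. With $u=\LL_\nu-\LL_{\nu'}\ge0$,
\[
\Sigma(\nu)-\Sigma(\nu')=\int u\,d(\nu+\nu')\ge\int u\,d(\nu'-\nu)=-\Sigma(\nu-\nu'),
\]
and the right side is positive by \cite[Lemma I.1.8]{ST}.

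For (iv), $\vol\cW_N=\frac1{N!}\int|\Delta(\lambda)|^2d\lambda$, where the integral runs over a subset of the ball $\sum|\lambda_i|^2\le R^2N$. That ball has volume at most $C^N$. Now apply (ii) to near-maximizers of $|\Delta|$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bas} A. Basak, Spectral properties of random perturbations of non-normal Toeplitz matrices, arXiv:2509.13274.
\bibitem{BPZ0} A. Basak, E. Paquette and O. Zeitouni, Regularization of non-normal matrices by Gaussian noise---the banded Toeplitz and twisted Toeplitz cases, Forum Math. Sigma 7 (2019), e3.
\bibitem{BPZ} A. Basak, E. Paquette and O. Zeitouni, Spectrum of random perturbations of Toeplitz matrices with finite symbols, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{BAZ} G. Ben Arous and O. Zeitouni, Large deviations from the circular law, ESAIM Probab. Statist. 2 (1998).
\bibitem{Ber} B. Berndtsson, Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains, Ann. Inst. Fourier 56 (2006).
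\bibitem{BL} B. Berndtsson and L. Lempert, A proof of the Ohsawa--Takegoshi theorem with sharp estimates, J. Math. Soc. Japan 68 (2016).
\bibitem{Bia} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997).
\bibitem{Blo} Z. B\l ocki, A lower bound for the Bergman kernel and the Bourgain--Milman inequality, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014.
\bibitem{BS} A. B\"ottcher and B. Silbermann, Introduction to Large Truncated Toeplitz Matrices, Springer, 1999.
\bibitem{BZ} R. Butez and O. Zeitouni, Universal large deviations for Kac polynomials, Electron. Commun. Probab. 22 (2017).
\bibitem{CHM} D. Chafa\"i, A. Hardy and M. Ma\"ida, Concentration for Coulomb gases and Coulomb transport inequalities, J. Funct. Anal. 275 (2018).
\bibitem{DH} E. B. Davies and M. Hager, Perturbations of Jordan matrices, J. Approx. Theory 156 (2009).
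\bibitem{DZ} A. Dembo and O. Zeitouni, Large Deviations Techniques and Applications, 2nd ed., Springer, 1998.
\bibitem{DS} R. B. Dozier and J. W. Silverstein, On the empirical distribution of eigenvalues of large dimensional information-plus-noise-type matrices, J. Multivariate Anal. 98 (2007).
\bibitem{EKS} A. Edelman, E. Kostlan and M. Shub, How many eigenvalues of a random matrix are real?, J. Amer. Math. Soc. 7 (1994).
\bibitem{Gin} J. Ginibre, Statistical ensembles of complex, quaternion, and real matrices, J. Math. Phys. 6 (1965).
\bibitem{GWZ} A. Guionnet, P. M. Wood and O. Zeitouni, Convergence of the spectral measure of non-normal matrices, Proc. Amer. Math. Soc. 142 (2014).
\bibitem{GZ} A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, Electron. Commun. Probab. 5 (2000).
\bibitem{HL} U. Haagerup and F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, J. Funct. Anal. 176 (2000).
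\bibitem{Hir} I. I. Hirschman, Jr., The spectra of certain Toeplitz matrices, Illinois J. Math. 11 (1967).
\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, Zeros of Gaussian Analytic Functions and Determinantal Point Processes, Amer. Math. Soc., 2009.
\bibitem{MO} A. Maltsev and M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, Probab. Theory Related Fields (2024).
\bibitem{Noe} L. No\"el, Probabilistic Weyl law for twisted Toeplitz matrices with rough symbols, arXiv:2604.07370.
\bibitem{PH} D. Petz and F. Hiai, Logarithmic energy as an entropy functional, Contemp. Math. 217 (1998).
\bibitem{ST} E. B. Saff and V. Totik, Logarithmic Potentials with External Fields, Springer, 1997.
\bibitem{SS} P. Schmidt and F. Spitzer, The Toeplitz matrices of an arbitrary Laurent polynomial, Math. Scand. 8 (1960).
\bibitem{SV1} J. Sj\"ostrand and M. Vogel, Toeplitz band matrices with small random perturbations, Indag. Math. 32 (2021).
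\bibitem{SV2} J. Sj\"ostrand and M. Vogel, General Toeplitz matrices subject to Gaussian perturbations, Ann. Henri Poincar\'e 22 (2021).
\bibitem{Sn} P. \'Sniady, Random regularization of Brown spectral measure, J. Funct. Anal. 193 (2002).
\bibitem{TVK} T. Tao and V. Vu, with an appendix by M. Krishnapur, Random matrices: universality of ESDs and the circular law, Ann. Probab. 38 (2010).
\bibitem{TE} L. N. Trefethen and M. Embree, Spectra and Pseudospectra, Princeton Univ. Press, 2005.
\bibitem{VZ} M. Vogel and O. Zeitouni, Deterministic equivalence for noisy perturbations, arXiv:2001.09024.
\bibitem{ZZ} O. Zeitouni and S. Zelditch, Large deviations of empirical measures of zeros of random polynomials, Int. Math. Res. Not. (2010).
\end{thebibliography}

\end{document}
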